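# SIMPLE CENTRAL ZEROS OF HECKE $L$-FUNCTIONS OF CM FIELDS IN ANTICYCLOTOMIC TOWERS OF RANK TWO

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K$ be a quartic CM field and let $S$ be a finite set of primes. Let $\lambda$ run over the self-dual Hecke characters of $K$ of weight one and root number $-1$ that are unramified outside $S$. We prove that $L(s,\lambda)$ has a simple central zero for all but finitely many $\lambda$. We prove the same over an arbitrary CM field when $\lambda$ varies in an anticyclotomic ring class tower of $\mathbb Z_p$-rank two. This extends the odd case of a theorem of Rohrlich on imaginary quadratic fields.

## 0. Introduction

Let $K$ be a CM field with maximal totally real subfield $F$ of degree $g$. Let $c:x\mapsto\bar x$ be complex conjugation, and let $\kappa$ be the quadratic character of $K/F$. A unitary Hecke character $\lambda$ of $K$ is called *self-dual of weight one* if

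1. its restriction to $\mathbb A_F^\times$ is $\kappa$;
2. each of its archimedean components is $z\mapsto (z/|z|)^{\pm1}$.

If $\mathfrak f$ is the conductor of $\lambda$ and $A=(2\pi)^{-g}(|D_K|N\mathfrak f)^{1/2}$, then
$$\Lambda(s,\lambda)=A^s\,\Gamma(s+\tfrac12)^gL(s,\lambda)=W(\lambda)\Lambda(1-s,\lambda),\qquad W(\lambda)=\pm1 .$$
This is the $L$-function of a Hilbert newform $\pi(\lambda)$ of parallel weight two and trivial central character.

A Hecke character $\chi$ is *anticyclotomic* if it has finite order and is trivial on $\mathbb A_F^\times$. Twisting by $\chi$ preserves (1) and (2). If $P$ is a set of primes of $F$ above $p$, the anticyclotomic characters unramified outside $P$ cut out a tower of $\mathbb Z_p$-rank $\sum_{\mathfrak p\in P}[F_{\mathfrak p}:\mathbb Q_p]$. One asks whether the central order of $L(s,\lambda\chi)$ is the least one allowed by the root number, with only finitely many exceptions in the tower. The closest earlier results are these.

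1. Rohrlich [Ro] gave a positive answer for the characters of CM elliptic curves over $\mathbb Q$, allowing any finite set of ramified primes. Jia [Ji] extended it to all imaginary quadratic fields.
2. Over totally real fields, Cornut–Vatsal [CV] and Aflalo–Nekovář [AN] proved, under local hypotheses, that CM points are non-trivial at some character of each large conductor.
3. For root number $-1$ and suitable ordinary $p$, Burungale–Disegni [BD] proved the non-vanishing of $p$-adic heights outside a set of characters that is not Zariski dense. Such a set is finite in rank one, but can be infinite in higher rank.
4. For root number $+1$, Burungale–He–Tian–Ye [BHTY] gave a positive answer over every CM field when $P$ is one prime of degree one, unramified in $K$.

We settle the case of root number $-1$ in rank two.

**Theorem 1.** *Let $K$ be a quartic CM field and $S$ a finite set of rational primes. Then $L'(\frac12,\lambda)\ne0$ for all but finitely many self-dual characters $\lambda$ of weight one that are unramified outside $S$ and have $W(\lambda)=-1$.*

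**Theorem 2.** *Let $K$ be any CM field and $\lambda_0$ a self-dual character of weight one. Let $P$ be a set of primes of $F$ above a prime $p$, with $\sum_{\mathfrak p\in P}[F_{\mathfrak p}:\mathbb Q_p]=2$. Then $L'(\frac12,\lambda_0\chi)\neq0$ for all but finitely many anticyclotomic $\chi$ that are unramified outside $P$ and have $W(\lambda_0\chi)=-1$.*

No condition is imposed on the splitting of the primes or on class numbers. We prove nothing about root number $+1$ or about towers of rank three or more.

As in [Ro], the derivative is averaged over Galois conjugates. In rank two an orbit of about $q$ characters can have conductor of norm $q^4$. The mean then has a main term of size $\log q$, and the spacing of algebraic points bounds the other terms only by $\log^2q$. The main step is a power saving over this spacing bound, for points near a $p$-adic one-parameter subgroup, uniformly in the subgroup. It combines the determinant method of Bombieri–Pila [BP] and Heath-Brown [HB], major arcs in the manner of Huxley [Hu], and a sublevel estimate of the kind used by Kleinbock–Margulis [KM].

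Before stating the consequences we recall a fact about signs. Compute $W(\lambda)$ with an additive character of $\mathbb A_K/K$ trivial on $\mathbb A_F$. It becomes a product of local signs over the places of $F$. The sign at a split place is $1$, and the sign at an inert place changes with the parity of the conductor exponent [GGP, §3].

Now let $P$ be as in Theorem 2, with $p$ odd and every prime of $P$ split in $K$. Let $K_m$ be the layer of degree $p^{2m}$ in the corresponding $\mathbb Z_p^2$-extension of $K$. The characters of $\operatorname{Gal}(K_m/K)$ are trivial at all non-split places, so twisting by them does not change root numbers.

**Corollary 1.** *If $W(\lambda_0)=-1$, the central order of $L(s,\lambda_0\circ N_{K_m/K})$ is $p^{2m}+c_1$ for all large $m$, with $c_1$ constant.*

Suppose that $\pi(\lambda)$ is supercuspidal at some finite place. It then corresponds to an abelian variety $B_\lambda/F$ in the Jacobian of a Shimura curve. If the central zero of $L(s,\lambda)$ is simple, then $B_\lambda(F)$ has rank $\dim B_\lambda$. This is the theorem of Yuan–Zhang–Zhang [YZZ] and Nekovář [Ne], applied over an auxiliary CM extension other than $K$. By Faltings' isogeny theorem, $\operatorname{Res}_{K_m/F}B_{\lambda_0}$ is isogenous to a product of varieties $B_{\lambda_0\chi}$. Hence we obtain

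**Corollary 2.** *If $W(\lambda_0)=-1$ and $\pi(\lambda_0)$ is supercuspidal at some finite place, then $B_{\lambda_0}(K_m)$ has rank $2p^{2m}\dim B_{\lambda_0}+c_2$ for all large $m$, with $c_2$ constant.*

## 1. The mean over a Galois orbit

This section reduces both theorems to the non-vanishing of a mean value. For $\sigma\in\operatorname{Aut}(\mathbb C)$ define $\lambda^\sigma$ by
$$\lambda^\sigma(\mathfrak a)N\mathfrak a^{1/2}=\sigma\big(\lambda(\mathfrak a)N\mathfrak a^{1/2}\big).$$
It is self-dual of weight one, with the same conductor and root number as $\lambda$. We use three known results.

- (i) If $L(\frac12,\lambda)\neq0$, then $L(\frac12,\lambda^\sigma)\ne0$ [Sh].
- (ii) If $W(\lambda)=1$, then some quadratic twist of $\pi(\lambda)$ has non-zero central value [FH, Theorem B].
- (iii) Let $\pi$ be a Hilbert newform of parallel weight two. Let $\nu$ be a finite order Hecke character of $K$ whose restriction to $\mathbb A_F^\times$ is inverse to the central character of $\pi$. If $L(s,\pi_K\otimes\nu)$ has sign $-1$, its central derivative vanishes exactly when the associated Heegner points vanish [YZZ, Theorem 1.2]. In particular this vanishing is invariant under $\operatorname{Aut}(\mathbb C)$.

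The next lemma uses the factorization employed in [BD].

**Lemma 1.** *If $W(\lambda)=-1$ and $L'(\frac12,\lambda)=0$, then $L'(\frac12,\lambda^\sigma)=0$.*

*Proof.* The compact group $\prod K_v^\times/F_v^\times$, taken over the non-split places, injects into $\mathbb A_K^\times/K^\times\mathbb A_F^\times$. So there is an anticyclotomic $\chi_1$ that has conductor exponent one at one inert place prime to $\mathfrak f$ and is trivial at all other non-split places. Then $W(\lambda^{-1}\chi_1)=1$. By (ii) there is a self-dual $\lambda_1$, with the infinity type of $\lambda^{-1}$, such that $L(\frac12,\lambda_1)\ne0$.

The character $\lambda\lambda_1$ is anticyclotomic, so it defines a projective dihedral representation of $\operatorname{Gal}(\bar F/F)$. By Tate's lifting theorem [Se, §6], $\lambda\lambda_1=\nu/(\nu\circ c)$ for some $\nu$ of finite order. The newform $\pi$ induced from $\lambda/\nu$ satisfies the hypotheses of (iii), and
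$$L(s,\pi_K\otimes\nu)=L(s,\lambda)L(s,\lambda_1).$$
Now (iii) gives $L'(\frac12,\lambda^\sigma)L(\frac12,\lambda_1^\sigma)=0$, and (i) finishes the proof. ∎

We treat the two theorems together. In Theorem 1, let $P$ be the set of all primes of $F$ above $S$. There are finitely many infinity types, so we may write $\lambda=\lambda_0\chi$ with $\lambda_0$ fixed. In Theorem 2, put $S=\{p\}$ and $\lambda=\lambda_0\chi$. Implied constants may depend on $K$, $P$ and $\lambda_0$, but not on $\chi$.

Let $E$ be the number field generated by the values $\lambda_0(\mathfrak a)N\mathfrak a^{1/2}$. The orders of the characters $\chi$ involve only finitely many primes. Fix an integer $e$ divisible by these primes and such that $E\cap\mathbb Q^{\rm ab}\subset\mathbb Q(\mu_e)$. Put
$$\psi=\chi^e .$$
For every integer $b$, some automorphism of $\mathbb C$ over $E$ sends $\chi$ to $\chi^{1+eb}$. Thus every $\lambda\psi^b$ is conjugate to $\lambda$. In particular the conductor of $\psi$ divides $\mathfrak f$.

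For $p\in S$ put $F_p=\prod_{\mathfrak p\in P,\,\mathfrak p|p}F_{\mathfrak p}$ and $K_p=K\otimes_FF_p$. Let $O_p$ be the ring of integers of $K_p$, and put
$$\mathfrak g_p=\{\xi\in p^4O_p:\bar\xi=-\xi\}\cong\mathbb Z_p^2 .$$
Let $q_p$ be the order of the character $\psi\circ\exp$ of $\mathfrak g_p$, and let $q=\prod q_p$. Since $\chi$ is trivial on $F_p^\times\exp(eq_p\mathfrak g_p)$, we have $q\le N\mathfrak f\ll q^4$. So we may assume $q$ large, and
$$A\ll q^2,\qquad \log A\asymp\log q. \tag{1.1}$$

Choose homomorphisms $\iota_1,\iota_2:K_p\to\mathbb C_p$ of $\mathbb Q_p$-algebras that differ on $F_p$. Let $F_0$ be the subfield of $F$ on which they agree. It is a proper subfield, and in Theorem 1 it is $\mathbb Q$ for every $p$. If $[F:F_0]=2$, the common restriction of $\iota_1,\iota_2$ to $F_0$ is fixed by $\operatorname{Gal}(\bar{\mathbb Q}_p/\mathbb Q_p)$. It then defines a place $v_p$ of $F_0$ with completion $\mathbb Q_p$, and $K_p=K\otimes_{F_0}\mathbb Q_p$.

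If $K/F_0$ is a biquadratic extension, let $T=\operatorname{Gal}(K/F_0)\setminus\{1,c\}$. Otherwise let $T$ be empty. For $\tau\in T$, let $q_\tau$ be the product over $p\in S$ of the orders of $\psi\circ\exp$ on the fixed lines $\mathfrak g_p^\tau$. Since $\mathfrak g_p^\tau+\mathfrak g_p^{c\tau}\supset2\mathfrak g_p$, we have
$$q_\tau q_{c\tau}\gg q. \tag{1.2}$$
Call $\chi$ *$\tau$-special* if $q_\tau\le\log^2q$, and *generic* if it is not special for any $\tau\in T$.

Assume from now on that $W(\lambda)=-1$. The functional equation gives
$$\tfrac12L'(\tfrac12,\lambda)=\frac1{2\pi i}\int_{(2)}\Gamma(1+u)^gL(\tfrac12+u,\lambda)A^u\frac{du}{u^2}.$$
Call an integral ideal $\mathfrak c$ of $K$ *primitive* if it is prime to $\bar{\mathfrak c}$. The primes ramified in $K/F$ divide $\mathfrak f$. Hence each integral ideal prime to $\mathfrak f$ is uniquely the product of an ideal of $F$ and a primitive ideal.

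Let $\Sigma$ be the set of primitive ideals $\mathfrak c$ prime to $\mathfrak f$ with $\psi(\mathfrak c)=1$. The mean of $\frac12L'(\frac12,\lambda\psi^b)$ over $b$ is
$$\mathcal M=\sum_{\mathfrak c\in\Sigma}\frac{\lambda(\mathfrak c)}{N\mathfrak c^{1/2}}\,U\Big(\frac{N\mathfrak c}A\Big),$$
where
$$U(x)=\frac1{2\pi i}\int_{(2)}\Gamma(1+u)^gL_{\mathfrak f}(1+2u,\kappa)x^{-u}\frac{du}{u^2}.$$
Here $L_{\mathfrak f}$ lacks the Euler factors at the primes below $\mathfrak f$, so it is one of finitely many functions. We have $U(x)\ll x^{-2}$, and a shift of the contour gives
$$U(x)=L_{\mathfrak f}(1,\kappa)\log(1/x)+O(1)\qquad(x\le1). \tag{1.3}$$

By Lemma 1, both theorems follow if $\mathcal M\ne0$ for large $q$. We show this in §2 for generic $\chi$ and in §3 for special $\chi$. Both arguments depend on the next estimate, which is proved in §§4–6.

**Proposition 1.** *There is $\delta\in(0,1)$ such that the following holds for large $q$ and all $Q\ge1$, with*
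$$\mathcal B(Q)=Q^{1-\delta}+Q(Q/q)^\delta+Q^2/q .$$

(a) *If $\chi$ is generic, the number of $\mathfrak c\in\Sigma$ with $N\mathfrak c\le Q^2$ is $\ll\mathcal B(Q)+Q/\log^2q$.*

(b) *If $\chi$ is $\tau$-special, the number of $\mathfrak c\in\Sigma$ with $N\mathfrak c\le Q^2$ and $\mathfrak c^\tau\ne\mathfrak c$ is $\ll\mathcal B(Q)$. It is zero for $Q\le q^\delta$.*

Sum these bounds over dyadic $Q$ against $Q^{-1}|U(Q^2/A)|$. By (1.1) we have $Q/q\ll(Q^2/A)^{1/2}$, so every term other than $Q^{1-\delta}$ contributes $O(1)$. For generic $\chi$ and $Q_0\ge1$ this gives
$$\sum_{\mathfrak c\in\Sigma,\ N\mathfrak c>Q_0^2}N\mathfrak c^{-1/2}|U(N\mathfrak c/A)|\ll1+Q_0^{-\delta}\log q . \tag{1.4}$$
For $\tau$-special $\chi$ it gives
$$\sum_{\mathfrak c\in\Sigma,\ \mathfrak c^\tau\ne\mathfrak c}N\mathfrak c^{-1/2}|U(N\mathfrak c/A)|\ll1 . \tag{1.5}$$

## 2. Generic characters

We show here that $\mathcal M$ cannot vanish along an infinite sequence of generic characters. The set $\Sigma$ may contain non-trivial ideals of small norm, and we must check that they do not cancel the term $\mathfrak c=(1)$.

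Pass to a subsequence on which the set of primes dividing $\mathfrak f$ is constant. The map $\mathfrak c\mapsto\mathfrak c/\bar{\mathfrak c}$ identifies the primitive ideals prime to $\mathfrak f$ with a free abelian group $J$. It has one generator $\mathfrak P$ for each pair of split primes $\{\mathfrak P,\bar{\mathfrak P}\}$ not dividing $\mathfrak f$. Both $\lambda$ and $\psi$ are characters of $J$, and $\Sigma$ is a subgroup.

By a diagonal argument we may assume that $\lambda$ converges pointwise to a character $\lambda_\infty$ of $J$, and that $\Sigma$ converges pointwise to a subgroup $\Sigma_\infty$. By Proposition 1(a), $\Sigma_\infty$ has $O(Q^{1-\delta})$ elements of norm at most $Q^2$. Hence
$$G(\mu)=\sum_{\mathfrak c\in\Sigma_\infty}\mu(\mathfrak c)N\mathfrak c^{-1/2}$$
converges absolutely. It is a continuous function of mean $1$ on the compact dual group $\hat J$. By (1.3) and (1.4),
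$$\mathcal M/\log A\longrightarrow L_{\mathfrak f}(1,\kappa)\,G(\lambda_\infty).$$

It remains to see that $G$ has no zero. For $0<x<1$ and $|z|=1$ put
$$\mathcal P(x,z)=\sum_{k\in\mathbb Z}x^{|k|}z^k=\frac{1-x^2}{(1-xz)(1-x\bar z)}>0 .$$
Let $\Sigma_\infty^\perp\subset\hat J$ be the annihilator of $\Sigma_\infty$, with its Haar probability measure. Then
$$G(\mu)=\lim_{X\to\infty}\int_{\Sigma_\infty^\perp}\ \prod_{N\mathfrak P\le X}\mathcal P\big(N\mathfrak P^{-1/2},\mu\nu(\mathfrak P)\big)\,d\nu,$$
where the product is over the generators of $J$. If $\mu_1$ differs from $\mu$ at finitely many generators, this formula gives $0\le G(\mu_1)\le C\,G(\mu)$ for some finite $C$. Such $\mu_1$ are dense in $\hat J$. So one zero of $G$ would force $G$ to vanish identically, although its mean is $1$.

## 3. Special characters

Here we prove that $\mathcal M\gg\log q/\log\log q$ when $\chi$ is $\tau$-special. By (1.5) we need only consider the ideals with $\mathfrak c^\tau=\mathfrak c$. Their contribution is the mean, over $\mu=\lambda\psi^b$, of
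$$\frac1{2\pi i}\int_{(2)}\Gamma(1+u)^gL_{\mathfrak f}(1+2u,\kappa)D(\tfrac12+u,\mu)A^u\frac{du}{u^2}. \tag{3.1}$$
In this formula $D(s,\mu)=\sum\mu(\mathfrak c)N\mathfrak c^{-s}$, summed over all $\tau$-stable primitive ideals prime to $\mathfrak f$.

Let $M=K^\tau$, a CM quadratic extension of $F_0$. The series $D$ has an Euler product over the primes of $F_0$. A prime that does not split in $M$ contributes $1$. Above a prime that splits in $M$ there are two $\tau$-orbits of primes of $K$, with products $\mathfrak L$ and $\bar{\mathfrak L}$. Its factor is $\mathcal P(N\mathfrak L^{-s},\mu(\mathfrak L))$ if $\mathfrak L$ is prime to $\mathfrak f$, and $1$ otherwise.

The restriction $\mu_M$ of $\mu$ to $\mathbb A_M^\times$ is trivial on $\mathbb A_{F_0}^\times$, because $\kappa$ is the base change of a quadratic character of $F_0$. Comparing Euler factors, we find
$$D(s,\mu)=E_\mu(s)\,\frac{L(2s,\mu_M)}{\zeta_{F_0}(4s)}.$$
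The factor $E_\mu$ comes from a fixed finite set of primes, and $E_\mu^{\pm1}$ is holomorphic and uniformly bounded for $\Re s\ge\frac14$. The Euler product also shows that $D(s,\mu)>0$ for real $s>\frac12$.

The archimedean components of $\mu_M$ are $(z/|z|)^k$ with $|k|\le2$, and its conductor has norm $\ll q_\tau^2\le\log^4q$. Move the contour in (3.1) to $\Re u=-\frac18$. By the convexity bound the new integral is $O(A^{-1/8}\log^4q)$.

If $\mu_M$ is trivial, the pole at $u=0$ is triple, and its residue is $\gg\log^2q$. Otherwise the residue is
$$L_{\mathfrak f}(1,\kappa)\,D(\tfrac12,\mu)\Big(\log A+2\frac{L'}{L}(1,\mu_M)+O(1)\Big).$$
When $\mu_M^2\ne1$, the classical zero-free region [IK, Chapter 5] gives
$$L(1,\mu_M)^{-1}\ll\log\log q,\qquad \frac{L'}{L}(1,\mu_M)\ll\log\log q .$$
These bounds also hold for quadratic $\mu_M$, since only finitely many such characters can occur. The residue is real and $D(\frac12,\mu)>0$. So (3.1) is $\gg\log q/\log\log q$ for every $\mu$, as required.

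## 4. Ideals in the kernel of $\psi$

We now reduce Proposition 1 to a statement about algebraic numbers near a $p$-adic curve. Write $H_E$ for the multiplicative height relative to a number field $E$. Liouville's inequality says that $|\iota\gamma|\ge H_E(\gamma)^{-1}$ for $\gamma\in E^\times$ and every embedding $\iota:E\to\mathbb C_p$.

Consider a set of primitive ideals $\mathfrak c$, prime to $P$ and of norm at most $Q^2$, on which $\psi$ is constant. Fix integral representatives $\mathfrak r$ of the ideal classes, prime to $P$. For each $\mathfrak c$ choose one generator $\alpha$ of the appropriate product $\mathfrak c\mathfrak r$. Sort these generators according to $\mathfrak r$ and to their classes in the finite groups $O_p^\times/O_{F_p}^\times\exp\mathfrak g_p$.

We obtain $O(1)$ sets, which we call *cells of size parameter $Q$*. Their elements will be called *points*. Each point has norm $\ll Q^2$. Distinct points of a cell are distinct modulo $F^\times$, because the ideals are primitive.

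Fix a cell $\mathcal C$ and a point $\alpha_0\in\mathcal C$. Every $\alpha\in\mathcal C$ can be written in $K_p$ as
$$\alpha=\alpha_0\,u_p(\alpha)\exp\xi_p(\alpha),\qquad u_p(\alpha)\in O_{F_p}^\times,\quad \xi_p(\alpha)\in\mathfrak g_p .$$
The numbers $\psi(\exp\xi_p(\alpha))$, for $p\in S$, have coprime orders and product $1$. So each of them is $1$. Choose a basis $\xi_1,\xi_2$ of $\mathfrak g_p$ in which the kernel of $\psi\circ\exp$ is $\mathbb Z_p\xi_1+q_p\mathbb Z_p\xi_2$. Then
$$\xi_p(\alpha)=t\,\xi_1+y\,\xi_2,\qquad t\in\mathbb Z_p,\quad y\in q_p\mathbb Z_p .$$
The matrix $(\iota_k\xi_l)$ and its inverse are bounded, because $\mathfrak g_p$ is a fixed lattice. Put $a=\iota_1\xi_1$ and $b=\iota_2\xi_1$, so that $\max(|a|,|b|)\asymp1$.

For distinct points $\alpha_i,\alpha_j$ put $\Delta_{ij}=\alpha_i\bar\alpha_j-\bar\alpha_i\alpha_j$. This is a non-zero integer of $K$ of norm $\ll Q^4$. With $\xi_{ij}=\xi_p(\alpha_i)-\xi_p(\alpha_j)$, we have in $K_p$
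$$\Delta_{ij}=2\alpha_0\bar\alpha_0\,u_p(\alpha_i)u_p(\alpha_j)\sinh\xi_{ij}. \tag{4.1}$$
It follows that
$$\prod_{p\in S}|\iota_1\xi_{ij}\cdot\iota_2\xi_{ij}|_p\gg Q^{-2}. \tag{4.2}$$
Thus there is a constant $C_0$ with the following *spacing property*: if an integer $r_1>C_0Q$ is composed of primes of $S$, then the vectors $(\xi_p(\alpha))_{p\in S}$ are distinct modulo $r_1$. Choose $r_1\asymp Q$ to be a divisor or a multiple of $q$. We get
$$|\mathcal C|\ll Q+Q^2/q . \tag{4.3}$$

For $\tau\in T$ put $\theta_\tau=(1-c)(1-\tau)$. The following improvement of (4.3) is proved in §5 and §6.

**Proposition 2.** *There is a constant $C$ with the following property. Fix a sufficiently small $\varepsilon>0$. Let $1\le Q\le q$ and put $R=\min(q/Q,Q^\varepsilon)$. Then, for some fixed $\delta_1>0$, each cell satisfies one of the following.*

1. *$|\mathcal C|\ll QR^{-\delta_1}$.*
2. *For some $\tau\in T$, the number $\alpha^{\theta_\tau}$ is the same for all $\alpha\in\mathcal C$, and $H_K(\alpha^{\theta_\tau})\ll R^C$.*

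A cell of the second kind will be called a *$\tau$-cell*. In a $\tau$-cell we have $\xi_p(\alpha)\in\mathfrak g_p^\tau$, and hence $\xi_p(\alpha)\in q_\tau\mathfrak g_p^\tau$. Apply the spacing property with $r_1\asymp Q$ a divisor or a multiple of $q_\tau$. This gives
$$|\mathcal C|\ll1+Q/q_\tau . \tag{4.4}$$

For a fractional ideal $\mathfrak d$, let $H(\mathfrak d)$ be the norm of its denominator.

**Lemma 2.** *There is $\delta_0>0$ such that the following holds for large $q$. If $\chi$ is $\tau$-special, $\mathfrak c\in\Sigma$ and $H(\mathfrak c^{\theta_\tau})\le q^{\delta_0}$, then $\mathfrak c^\tau=\mathfrak c$.*

*Proof.* Write $\theta=\theta_\tau$ and $M=K^\tau$. The restriction of $\psi^{q_\tau}$ to $\mathbb A_M^\times$ has bounded conductor, hence bounded order. So there is $m\ll q_\tau$ such that $\varphi=\psi^m$ is trivial on $\mathbb A_M^\times$. Then $\varphi\circ\tau=\varphi\circ c=\varphi^{-1}$.

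Let $S'$ be the set of $p\in S$ for which $\varphi$ is non-trivial on $O_p^\times$. For $p\in S'$, the symmetry just noted shows that $\varphi$ ramifies at every prime of $K_p$. These primes divide $\mathfrak f$, so they do not divide $\mathfrak c$. Moreover $\varphi(\mathfrak c^\theta)=\varphi(\mathfrak c)^4=1$.

For a fixed integer $k$ we can write $\mathfrak c^k=(\alpha)$ with $\alpha\equiv1\bmod p^4O_p$ for all $p\in S'$. Put $\gamma=\alpha^\theta$. For $p\in S'$ we have $\gamma=\exp\xi_p$ with $\xi_p\in\mathfrak g_p^{c\tau}$. As above, $\varphi(\exp\xi_p)=1$ for each such $p$.

Take the prime $p\in S$ with $q_p$ largest. The order of $\varphi\circ\exp$ on the line $\mathfrak g_p^{c\tau}$ is $\gg q_p/m$. Hence $p\in S'$, and
$$|\iota_1\gamma-1|\ll q^{-1/|S|}\log^2q .$$
All archimedean absolute values of $\gamma$ equal $1$, so $H_K(\gamma)=H(\mathfrak c^\theta)^k$. With $\delta_0=1/(2k|S|)$, Liouville's inequality forces $\gamma=1$. Thus $\mathfrak c/\bar{\mathfrak c}$ is $\tau$-stable, and so is its numerator $\mathfrak c$. ∎

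*Proof of Proposition 1.* Take $\varepsilon<\delta_0/(4C)$ in Proposition 2. Write $\mathfrak c\in\Sigma$ as $\mathfrak e\mathfrak c'$, with $\mathfrak e$ supported above $P$ and $\mathfrak c'$ prime to $P$. For fixed $\mathfrak e$, the ideals $\mathfrak c'$ fall into $O(1)$ cells of size parameter $Q/N\mathfrak e^{1/2}$. The series $\sum N\mathfrak e^{-x}$ converges for every $x>0$.

Use (4.3) for the cells whose parameter exceeds $q$, and Proposition 2 for the others. If $\delta$ is small, all cells other than the $\tau$-cells, $\tau\in T$, contribute $O(\mathcal B(Q))$ in total. Part (a) now follows from (4.4).

Suppose that $\chi$ is $\tau$-special. The $c\tau$-cells contribute $O(\mathcal B(Q))$, by (1.2) and (4.4). By (4.3), the ideals with $N\mathfrak e>q^{\delta_0/4}$ contribute $\ll Qq^{-\delta_0/16}+Q^2/q$, which is also $O(\mathcal B(Q))$. An ideal coming from one of the remaining $\tau$-cells has
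$$H(\mathfrak c^{\theta_\tau})\ll N\mathfrak e^2\,q^{C\varepsilon}\le q^{3\delta_0/4},$$
so it is $\tau$-stable by Lemma 2. Finally $H(\mathfrak c^{\theta_\tau})\le N\mathfrak c^2$ for every $\mathfrak c$. Lemma 2 therefore gives the last assertion of (b) when $\delta\le\delta_0/4$. ∎

## 5. Cells when $[F:F_0]\ge3$

In this case we show that the first alternative of Proposition 2 always holds. We have $S=\{p\}$. By (4.3) we may assume $R$ large, and by symmetry $|a|\ge|b|$.

Let $t_{ij}$ be the difference of the $t$-coordinates of two distinct points $\alpha_i,\alpha_j$. By (4.2),
$$\max(|t_{ij}|,q^{-1})\max(|bt_{ij}|,q^{-1})\gg Q^{-2}.$$
Since $q\ge QR$, this gives $|t_{ij}|\gg Q^{-1}\min(|b|^{-1/2},R)$. If $|b|\le R^{-1/2}$, we conclude that $|\mathcal C|\ll QR^{-1/4}$. So assume $|b|>R^{-1/2}$. We still have $|t_{ij}|\gg1/Q$.

Put $Z=R^{\varepsilon_1}$, where $\varepsilon_1>0$ is small and fixed. Take four distinct points whose $t$-coordinates lie in one ball of radius $Z/Q$, and form the cross-ratio
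$$\rho=\frac{\Delta_{12}\Delta_{34}}{\Delta_{13}\Delta_{24}}\in F^\times .$$
Compute its height from this numerator and denominator. The archimedean places contribute $\ll\prod_i N\alpha_i\ll Q^8$. Each of the four homomorphisms $K_p\to\mathbb C_p$ contributes at most $(Z/Q)^2$, and the other places contribute at most $1$. Hence
$$H_K(\rho)\ll Z^8 .$$

The units in (4.1) cancel in $\rho$. Also $q^{-1}/|bt_{ij}|\ll R^{-1/2}$ and $(Z/Q)^2\le R^{-1/2}$. Therefore
$$\iota_k\rho=\frac{t_{12}t_{34}}{t_{13}t_{24}}\big(1+O(R^{-1/2})\big)\qquad(k=1,2),$$
with the error measured $p$-adically. The algebraic number $\iota_1\rho/\iota_2\rho-1$ lies in a fixed number field and has height $\ll Z^{O(1)}$. If $\varepsilon_1$ is small, Liouville's inequality shows that it is zero. Thus $\rho\in F_0$.

Since $[K:F_0]\ge6$, we now have $H_{F_0}(\rho)\ll Z^{4/3}$. A second use of Liouville's inequality gives
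$$|t_{13}t_{24}|\ll Z^{4/3}|t_{12}t_{34}| . \tag{5.1}$$

Call a point *paired* if another point has $t$-coordinate within $Z^{1/6}/Q$ of its own. A ball of radius $Z/Q$ contains $O(Z^{5/6})$ unpaired points. Suppose that $\alpha_1,\alpha_3$ are paired points of this ball, with partners $\alpha_2,\alpha_4$, and that $|t_{13}|>Z^{1/6}/Q$. Then the four points are distinct and $|t_{24}|=|t_{13}|$. By (5.1), $|t_{13}|\ll Z^{5/6}/Q$.

So the ball contains $O(Z^{5/6})$ paired points as well. There are $O(Q/Z)$ balls, and therefore $|\mathcal C|\ll QZ^{-1/6}$.

## 6. Cells when $[F:F_0]=2$

This section completes the proof of Proposition 2. We map the cell into a quadric surface over $F_0$ and show that a large cell lies in one plane. Again $R$ may be assumed large.

Let $x\mapsto x'$ be the conjugation of $F/F_0$. Fix $\omega\in O_F\setminus F_0$, a non-zero purely imaginary $\vartheta\in O_K$, and a positive integer $d$ with $dO_K\subset O_F+O_F\vartheta$. For $d\alpha=k+l\vartheta$ put
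$$w(\alpha)=(kk',\ ll',\ kl'+k'l,\ \omega kl'+\omega'k'l)\in O_{F_0}^4 .$$
For $\mathbf n\in F_0^4$ we have
$$\mathbf n\cdot w(\alpha)=n_{++}\,\iota_1\alpha\,\iota_2\alpha+n_{+-}\,\iota_1\alpha\,\iota_2\bar\alpha+n_{-+}\,\iota_1\bar\alpha\,\iota_2\alpha+n_{--}\,\iota_1\bar\alpha\,\iota_2\bar\alpha, \tag{6.1}$$
where $\mathbf n\mapsto(n_{\pm\pm})$ is a fixed invertible linear map with algebraic coefficients. Let $|\cdot|_v$ be the maximum norm at a place $v$ of $F_0$, normalized for the product formula. Then $\prod_{v|\infty}|w(\alpha)|_v\ll Q$ for $\alpha\in\mathcal C$.

The vectors $w(\alpha)$ of three distinct points are linearly independent. Indeed, take a linear form in $(\iota_1\alpha,\iota_1\bar\alpha)$ that vanishes at the first point, and one in $(\iota_2\alpha,\iota_2\bar\alpha)$ that vanishes at the second. Their product does not vanish at the third. The same reasoning shows that if a plane $\mathbf n\cdot w=0$ contains three points, then (6.1) is not such a product. That is,
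$$n_{++}n_{--}-n_{+-}n_{-+}\ne0 . \tag{6.2}$$

For $p\in S$, the vector $w_p(t,y)=w(\alpha_0\exp(t\xi_1+y\xi_2))$ is a power series whose coefficients lie in $\mathbb Z_p^4$ and tend to zero. At the coordinates of a point $\alpha$, its value is a unit multiple of $w(\alpha)$. Put $f_p=\mathbf n\cdot w_p$. With $z_k=\iota_k(t\xi_1+y\xi_2)$, formula (6.1) becomes
$$f_p(t,y)=\sum c_{\pm\pm}\exp(\pm z_1\pm z_2), \tag{6.3}$$
where $c_{\pm\pm}$ are the four terms of (6.1) at $\alpha_0$. In particular $|c_{\pm\pm}|=|n_{\pm\pm}|$.

For $0\le x\le1$, the integer $\prod_p p^{\lceil x\,{\rm ord}_pq\rceil}$ divides $q$ and is $\asymp q^x$. Using two values of $x$, choose integers $r$ and $q^*=\prod q_p^*$ such that
$$r\asymp QR^{-1/6},\qquad q^*\asymp QR,\qquad r\mid q^*\mid q,\qquad q^*\mid r^3 .$$

Put $\mathbb Z_S=\prod_{p\in S}\mathbb Z_p$. For $m\mid r$, an *arc of modulus $m$* is a coset $I=t_0+m\mathbb Z_S$. A point lies in $I$ if its vector of $t$-coordinates does. An arc of modulus $r$ is *short*. A short arc is *rich* if it contains at least three points.

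Let $\|f_p\|_I$ be the maximum of $|f_p(t,y)|$ over $t,y\in\mathbb C_p$ with $|t-t_{0,p}|\le|m|_p$ and $|y|\le|q^*|_p$. For $\mathbf n\ne0$ define
$$h(\mathbf n,I)=C_1Q\prod_{v\notin\{v_p\,:\,p\in S\}}|\mathbf n|_v\ \prod_{p\in S}\|f_p\|_I ,$$
where $C_1$ is a large constant. By the product formula, this depends only on $I$ and the plane defined by $\mathbf n$.

**Lemma 3.**

(a) *If $h(\mathbf n,I)<1$, then all points of $I$ lie on the plane $\mathbf n$.*

(b) *If $\mathbf n$ is the plane through three points of a short arc $I$, then $h(\mathbf n,I)\le C_2R^{-1/2}$, with $C_2$ constant.*

(c) *Suppose that a part of $I$ of relative measure at least $\eta>0$ is covered by arcs $I'\subset I$ with $h(\mathbf n,I')\le\Theta$. Then $h(\mathbf n,I)\le(4|S|/\eta)^{3|S|}\Theta$.*

*Proof.* (a) For a point $\alpha$ of $I$ we have $\prod_v|\mathbf n\cdot w(\alpha)|_v\le h(\mathbf n,I)$. The product formula gives the claim.

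(b) Normalize $\mathbf n$ by $\mathbf n\cdot w=\det(w(\alpha_1),w(\alpha_2),w(\alpha_3),w)$. The first product in $h$ is then $\ll Q^3$. Up to a unit, $f_p(t,y)$ is the determinant of four values of $w_p$ on the polydisc of $I$.

Expand each column in the monomials $(t-t_0)^iy^j$. Only terms with four different pairs $(i,j)$ survive. Since $r\mid q^*\mid r^3$, four largest monomials on the polydisc are $1$, $t-t_0$, $(t-t_0)^2$ and $y$. Hence $\|f_p\|_I\le|r^3q^*|_p$, and
$$h(\mathbf n,I)\ll Q^4/(r^3q^*)\ll R^{-1/2}.$$

(c) For each $p$, fix a value $y_p$ at which $\|f_p\|_I$ is attained, and put $\phi(x)=f_p(t_{0,p}+mx,y_p)$. By (6.3), $\phi$ is a combination of four exponentials whose frequencies have absolute value at most $p^{-4}$. Its differential equation gives
$$|\phi^{(j)}(0)|\le p^{-4(j-3)}\max_{i\le3}|\phi^{(i)}(0)|\qquad(j\ge4).$$
As $|j!|\ge p^{1-j}$, the largest Taylor coefficient of $\phi$ occurs only among the first four. By the Weierstrass preparation theorem,
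$$|\phi(x)|=\|f_p\|_I\prod_i|x-x_i|\qquad(|x|\le1),$$
with at most three factors. So $|\phi(x)|<\beta^3\|f_p\|_I$ only on a subset of $\mathbb Z_p$ of measure at most $3\beta$.

Take $\beta=\eta/(4|S|)$. The exceptional sets for all $p$ together have relative measure less than $\eta$ in $I$. Thus one of the arcs $I'$ contains a $t$ with $|f_p(t_p,y_p)|\ge\beta^3\|f_p\|_I$ for every $p$. This gives $\beta^{3|S|}h(\mathbf n,I)\le\Theta$. ∎

*Proof of Proposition 2.* Let $\eta$ be the proportion of short arcs that are rich. Choose $r_1\asymp Q$ with $r_1>C_0Q$ and $r\mid r_1\mid q^*$. By the spacing property a short arc contains at most $r_1/r$ points. Hence
$$|\mathcal C|\le2r+\eta r_1\ll QR^{-1/6}+\eta Q .$$
If $\eta\le R^{-1/(7|S|)}$, the first alternative holds. Assume from now on that $\eta>R^{-1/(7|S|)}$.

*Step 1: the cell lies in a plane.* Start from $I_0=\mathbb Z_S$. Multiply the modulus by one prime at a time, always passing to a subarc in which the proportion of rich arcs is greatest. This gives a chain $I_0\supset I_1\supset\dots\supset I_\ell$ ending in a short arc, with proportion at least $\eta$ in every $I_j$. In particular $I_\ell$ is rich. Let $\mathbf n$ be the plane through three of its points. We claim that
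$$h(\mathbf n,I_j)\le(4|S|/\eta)^{3|S|}C_2R^{-1/2}\qquad(0\le j\le\ell). \tag{6.4}$$
The right side is $O(R^{-1/14})$.

For $j=\ell$ the claim follows from Lemma 3(b). Suppose it holds for $j+1$. The arc $I_{j+1}$ has relative measure $1/p$ in $I_j$ for some $p\in S$, so Lemma 3(c) gives $h(\mathbf n,I_j)\ll R^{-1/14}$. This is less than $1$. By Lemma 3(a), all points of $I_j$ lie on $\mathbf n$.

Therefore Lemma 3(b) applies, with this same $\mathbf n$, to every rich arc inside $I_j$. These arcs have relative measure at least $\eta$, and Lemma 3(c) gives (6.4) for $j$. Note that the constant in (6.4) does not grow during the induction.

We conclude that $h(\mathbf n,I_0)<1$, and that all of $\mathcal C$ lies on $\mathbf n$.

*Step 2: the plane has small height.* Put $Y=\prod_v|\mathbf n|_v\ge1$ and $\epsilon_p=\|f_p\|_{I_0}/|\mathbf n|_{v_p}$. By Step 1,
$$QY\prod_p\epsilon_p\ll1 . \tag{6.5}$$
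Fix $p$, and scale $\mathbf n$ so that $|\mathbf n|_{v_p}=1$. By Cauchy's inequalities, $f_p$, $\partial_tf_p$, $\partial_t^2f_p$, $\partial_yf_p$ and $\partial_t\partial_yf_p$ all have absolute value at most $\epsilon_pq_p^*$ at the origin.

Let $\partial_1,\partial_2$ be the derivatives with respect to $z_1,z_2$. They are bounded combinations of $\partial_t$ and $\partial_y$. Since $\partial_t=a\partial_1+b\partial_2$ and $\partial_k^2f_p=f_p$, we have
$$\partial_t\partial_1f_p=af_p+b\,\partial_1\partial_2f_p,\qquad \partial_t\partial_2f_p=a\,\partial_1\partial_2f_p+bf_p .$$
It follows that $f_p$, $\partial_1f_p$, $\partial_2f_p$ and $\partial_1\partial_2f_p$ are $\ll\epsilon_pq_p^*$ at the origin. These four values determine the $c_{\pm\pm}$ through a fixed linear map, and the largest $|c_{\pm\pm}|$ is $\asymp1$. Hence $\epsilon_p\gg1/q_p^*$ for every $p$. Now (6.5) gives
$$Y\ll R,\qquad \epsilon_p\ll R/q_p^* . \tag{6.6}$$

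*Step 3: identification of the plane.* Take the prime $p$ with $q_p^*$ largest, and keep the scaling $|\mathbf n|_{v_p}=1$. Then $q_p^*\gg R^{1/(\varepsilon|S|)}$. By (6.6), a small choice of $\varepsilon$ makes $\epsilon_p$ smaller than any prescribed power of $1/R$. By symmetry assume $|a|\ge|b|$, so that $|a|\asymp1$.

The bounds $|f_p(0)|,|\partial_tf_p(0)|\le\epsilon_p$ show that $c_{++}+c_{+-}$ and $c_{-+}+c_{--}$ are $\ll\epsilon_p+|b|$. The same bound then holds for
$$c_{++}c_{--}-c_{+-}c_{-+}=(c_{++}+c_{+-})c_{--}-c_{+-}(c_{-+}+c_{--}).$$
The left side is a unit times the non-zero number (6.2). By Liouville's inequality and (6.6), it is $\gg R^{-C_3}$, with $C_3$ depending only on $K$. So $|b|\gg R^{-C_3}$.

The frequencies of $f_p(t,0)$ are $\pm a\pm b$. Apply to this function the third order differential operator that annihilates three of its four exponentials, and evaluate at $t=0$. We obtain
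$$|n_{++}|,\,|n_{--}|\ll\frac{\epsilon_p}{|b(a+b)|},\qquad |n_{+-}|,\,|n_{-+}|\ll\frac{\epsilon_p}{|b(a-b)|},$$
whenever the denominators are non-zero. One of $|a+b|$ and $|a-b|$ is $\asymp1$. So one of these two pairs of coefficients is $\ll\epsilon_pR^{C_3}$. For small $\varepsilon$, Liouville's inequality forces that pair to vanish.

The absolute Galois group of $F_0$ permutes the four coefficients $n_{\pm\pm}$ as it permutes the four monomials in (6.1). The normal closure of $K/F_0$ has Galois group cyclic of order four, dihedral of order eight, or the four-group. In the first two cases this action is transitive, and we would get $\mathbf n=0$. Hence $K/F_0$ is biquadratic, and $\iota_2=\iota_1\circ\tau$ for some $\tau\in T$.

If $n_{++}=n_{--}=0$, then (6.1) and (6.2) give
$$\iota_1(\alpha^{\theta_\tau})=-n_{-+}/n_{+-}\qquad\text{for all }\alpha\in\mathcal C .$$
This number has height $\ll Y^C\ll R^C$, with $C$ depending only on $K$. If instead $n_{+-}=n_{-+}=0$, the same argument applies with $c\tau$ in place of $\tau$. In both cases the second alternative holds.

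This proves Proposition 2, and with it Theorems 1 and 2. ∎
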